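\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ncrank}{ncrank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\codim}{codim}

\title{Black-box Identity Testing of Noncommutative Rational Formulas over
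Every Field in Polynomial Time and Quadratic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rational Identity Testing (RIT) asks whether a noncommutative formula with
inverse gates is zero. Arvind, Chatterjee, and Mukhopadhyay gave
quasipolynomial-size hitting sets for it over $\Q$, first for inversion height
two~\cite{ACM22} and then for all heights~\cite{ACM24}. A recent preprint of
OpenAI~\cite{OAI26c} achieves polynomial size, again over $\Q$, with matrices of
dimension $\Omega(n^3s^2)$ for formulas of size $s$ in $n$ variables.

We construct polynomial-size hitting sets for rational formulas over
\emph{every} field. Over all large enough fields the matrices have dimension at
most $\binom{s+2}{2}+2$, whatever $n$ is, and small fields cost a logarithmic
factor. The same construction computes the noncommutative rank of a linear
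pencil in the black-box model in every characteristic. Over $\Q$ and over finite
fields, a \emph{single} matrix tuple of polynomial dimension suffices for both
problems. The new ingredient is a rank bound for Hankel matrices filled with
successive images of a field element under an automorphism: on these matrices, a
full $r\times r$ pencil has corank at most $\binom r2$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Algebraic complexity studies computations built from additions, multiplications
and inversions. One of its basic algorithmic tasks is to decide whether such a
computation yields zero. In the \emph{noncommutative} setting the variables stand
for matrices, and formulas with inverse gates, called \emph{rational formulas},
compute elements of the free skew field~\cite{Ami66}.

Inverses make this setting delicate. A rational formula is defined at a matrix
tuple only if each of its inverse gates receives an invertible matrix, and
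inverses cannot in general be moved to the top of the formula. The largest number
of inverse gates on a path from a leaf to the root is the \emph{inversion
height}. Hrube\v{s} and Wigderson~\cite{HW15} posed the \emph{rational identity
testing} problem (RIT), which is to decide whether a rational formula is zero
wherever it is defined. They reduced it to deciding whether a \emph{linear
pencil} $A_0+\sum_i A_ix_i$ is invertible over the free skew field. When the
pencil is given, this can be done in deterministic polynomial
time~\cite{GGOW16,IQS18}, and even in $\mathrm{NC}$~\cite{CGGRT26}.

In the \emph{black-box} model one may only evaluate the formula or the pencil at
matrix tuples. Derksen and Makam~\cite{DM17} showed that over a large field,
random matrices of dimension linear in the size suffice. The deterministic
question, raised in~\cite{GGOW16}, is to construct a \emph{hitting set}: a small
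explicit set of tuples that detects every nonzero formula of a given size.

For formulas without inverses, Forbes and Shpilka~\cite{FS13} gave hitting sets
of quasipolynomial size. Polynomial bounds were found in 2026, in characteristic
zero~\cite{OAI26b,BLM26,Lu26} and in positive characteristic~\cite{OAI26a}.
Nested inverses were first handled by Arvind, Chatterjee, and
Mukhopadhyay~\cite{ACM22}, whose hitting set for inversion height two over $\Q$
has size $(ns)^{O(\log ns)}$. They later obtained quasipolynomial size for all
heights~\cite{ACM24}. The strongest result we know of is due to
OpenAI~\cite{OAI26c}. It gives polynomial-size hitting sets for rational formulas
and for linear pencils over $\Q$, with matrices of dimension greater than
$2(n+1)^3(2s+1)^2$. Its proof rests on ordinary Wronskians in characteristic
zero. We know of no earlier polynomial-size hitting set for either class in
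positive characteristic.

Our main result removes the restriction on the field, and it reduces the
dimension to a quadratic function of the formula size alone. Throughout, $p$ is
zero or a prime, and $\PP$ is the prime field of characteristic $p$.

\begin{theorem}\label{thm:main}
Given $n,s$ and $p$, one can construct in deterministic time
$\poly(n,s,\log(p+2))$ a set $\cH\subseteq\M_N(\PP)^n$ of size at most
$J=O(n^2s^{19})$ with the following property. For every field $\F$ of
characteristic $p$, every nonzero $n$-variate rational formula over $\F$ of size
at most $s$, of any inversion height, is defined and invertible at some tuple of
$\cH$. The dimension is
\[
N=\binom{s+2}{2}+1\quad\text{if }p=0,\qquad\qquad
N=O\bigl(s^2\log(2ns)\bigr)\quad\text{if }p>0 .
\]
If $J$ distinct elements of $\F$ are given, then polynomially many field
operations produce such a set over $\F$ with $N\le\binom{s+2}{2}+2$, in every
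characteristic.
\end{theorem}

The construction also applies to arbitrary pencils. Here $\ncrank$ denotes the
rank over the free skew field.

\begin{theorem}\label{thm:pencil}
Given $n,r$ and $p$, one can construct in deterministic time
$\poly(n,r,\log(p+2))$ a set $\cH\subseteq\M_N(\PP)^n$ of size at most
$J=O(n^2r^{18})$ such that
\[
\max_{X\in\cH}\ \rank L(X)=N\cdot\ncrank L
\]
for every $n$-variate pencil $L$ with $\ncrank L\le r$, of any shape and over any
field $\F$ of characteristic $p$. Here $N=\binom r2+1$ if $p=0$, and
$N=O(r^2\log(2nr))$ if $p>0$. If $J$ distinct elements of $\F$ are given, one
obtains such a set over $\F$ with $N\le\binom r2+2$.
\end{theorem}

For formulas without inverses, a hitting set can be merged into one tuple by
taking a direct sum. This fails once inverses are present, since one singular
summand makes the whole evaluation undefined. Over an algebraically closed field
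no single tuple works at all, as the formulas $(x_1-c)^{-1}$ show. Over the
fields used in computation, one tuple is nevertheless enough.

\begin{theorem}\label{thm:point}
Let $\F$ be $\Q$ or a fixed finite field. Given $n$ and $s$, one can construct in
deterministic polynomial time one tuple $X\in\M_N(\F)^n$, with $N=O(n^2s^{20})$,
at which every nonzero $n$-variate rational formula over $\F$ of size at most $s$
is defined and invertible. Moreover, $\rank L(X)=N\cdot\ncrank L$ for every
$n$-variate pencil $L$ over $\F$ with $\ncrank L\le s$.
\end{theorem}

None of these statements restricts the constants in the formula or the pencil. We
have not tried to optimize the exponents $18$, $19$ and $20$.

\subsection*{Proof Idea}

Consider the pencil
\[
L=\begin{bmatrix}0&x_1&x_2\\-x_1&0&x_3\\-x_2&-x_3&0\end{bmatrix}.
\]
It is invertible over the free skew field, but singular at every scalar point. We
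must therefore substitute matrices, and choose them without seeing $L$. Suppose
the pencil has size $r$ and the matrices have dimension $d$. If the matrices lie
in a division algebra of index $d$, the rank of the evaluated pencil is a
multiple of $d$. So it suffices to find explicit matrices on which the corank is
less than $d$, and then to deform them into a division algebra.

This two-step plan is that of~\cite{OAI26c}. The second step goes back to the
regularity lemma of Ivanyos, Qiao, and Subrahmanyam~\cite{IQS17}, and division
algebras entered black-box RIT in~\cite{ACM22}. Our contribution is the first
step. In~\cite{OAI26c} it is carried out with $n+1$ matrices that expand every
small subspace by a factor greater than $n$. Such matrices must have dimension
greater than $n$, so a different argument is needed.

Let $\sigma$ be an automorphism of a field $K$. We substitute the Hankel matrices
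\[
R_i=\begin{bmatrix}
f_i&\sigma(f_i)&\cdots&\sigma^{d-1}(f_i)\\
\sigma(f_i)&\sigma^2(f_i)&\cdots&\sigma^{d}(f_i)\\
\vdots&\vdots&&\vdots\\
\sigma^{d-1}(f_i)&\sigma^{d}(f_i)&\cdots&\sigma^{2d-2}(f_i)
\end{bmatrix},\qquad 0\le i\le n,
\]
where $R_0$ accompanies the constant term. We assume only that the elements
$\sigma^l(f_i)$ appearing here are linearly independent over the fixed field of
$\sigma$. Univariate polynomials of degree $O(nd)$ achieve this in any
characteristic. Thus $n$ affects the degree of the entries, but not the
dimension.

The evaluated pencil is a block Hankel matrix. We read the left kernel of its
first $a$ block rows and $b$ block columns as a set of rows of $r$ skew
polynomials. These rows span a space of dimension at most $r$ over a skew field,
and the space shrinks as $b$ grows. If it fails to shrink at some step, the
Hankel structure forces it to be stable under $\sigma$. It is then defined over
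the fixed field, where linear independence separates the coefficients $A_i$. For
$b\ge a$ this contradicts the invertibility of the pencil. Hence the dimension
drops at every such step until it is zero, and the total corank is at most
$(r-1)+(r-2)+\cdots+1$.

For $r=1$ this is the classical Casoratian, or folded Wronskian, criterion used
in~\cite{GK16}. The principle that a filtration either has no gap or has an
invariant member is also old. It appears in Shidlovskii's lemma~\cite{Shi89} and
in the study of isomonodromic deformations (see~\cite{LL24}), which suggested our
argument. Varying the numbers of rows and columns separately is an idea
from~\cite{DM17}.

\subsection*{Organization}
Section~\ref{sec:prelim} collects what we need about pencils, skew Laurent series
and cyclic division algebras. Section~\ref{sec:hankel} proves the rank bound for
Hankel matrices. Section~\ref{sec:embed} moves these matrices into a division
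algebra, and Section~\ref{sec:together} derives
Theorems~\ref{thm:main}--\ref{thm:point}. Section~\ref{sec:conclusion} discusses
what remains open.

\section{Background and Notation}\label{sec:prelim}

We write $\M_N(\F)$ for the $N\times N$ matrices over $\F$. Rows and columns are
indexed from $0$. Automorphisms act entrywise on vectors and matrices. The symbol
$[k<j]$ equals $1$ if $k<j$ and $0$ otherwise.

\subsection{Algebraic Complexity}

A \emph{rational formula} over $\F$ is a tree whose leaves are variables or
elements of $\F$, and whose other nodes are binary sums, binary ordered products,
or inverses. Its \emph{size} is the number of nodes. It is \emph{nonzero} if it
is defined and takes a nonzero value at some matrix tuple over some extension of
$\F$. This is equivalent to computing a nonzero element of the free skew
field~\cite{Ami66,HW15}.

A \emph{pencil} is a matrix $L=A_0+\sum_{i=1}^nA_ix_i$ with the $A_i$ over $\F$.
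Its value at a tuple $X$ of $N\times N$ matrices is
$L(X)=A_0\otimes I_N+\sum_{i=1}^n A_i\otimes X_i$.

\begin{definition}
An $r\times r$ pencil $L$ is \emph{full} if $\rank L(X)>(r-1)N$ for some $N$ and
some tuple $X$ of $N\times N$ matrices over an extension of $\F$.
\end{definition}

The following standard fact is needed only for the statements that mention
$\ncrank$.

\begin{fact}[see \cite{FR04,HW15,IQS17}]\label{fact:ncrank}
Let $L$ be a pencil with $\ncrank L=\rho$. Then $\rank L(X)\le\rho N$ for every
tuple $X$ of $N\times N$ matrices. If $\rho\geq1$, then $L$ has a full
$\rho\times\rho$ submatrix.
\end{fact}

We use fullness through the easy direction of the shrunk subspace
criterion~\cite{FR04}.

\begin{lemma}\label{lem:shrunk}
Let $L=A_0+\sum_iA_ix_i$ be a full $r\times r$ pencil over $\F$. Let $E$ be an
extension of $\F$, and let $P\in E^{e\times r}$ have rank $e$. Then
$U=\{v\in E^r: PA_iv=0\text{ for }0\le i\le n\}$ has dimension at most $r-e$.
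\end{lemma}

\begin{proof}
Let $X$ witness fullness in dimension $N$. Ranks do not change under field
extension, so we may assume that $E$ contains the entries of $X$. The matrix
$(P\otimes I_N)L(X)$ has rank at least $\rank L(X)-(r-e)N>(e-1)N$. It vanishes on
$U\otimes E^N$, so its rank is at most $(r-\dim U)N$. Hence $r-\dim U\ge e$.
\end{proof}

The next lemma is the linearization of Hrube\v{s} and Wigderson~\cite{HW15},
applied one gate at a time as in~\cite{OAI26c}. We include the proof to fix the
sizes.

\begin{lemma}\label{lem:linearize}
For every nonzero rational formula $\Phi$ of size at most $s$ there are at most
$s$ full pencils, each of size at most $s+2$, such that $\Phi$ is defined and
invertible at every tuple at which all of them are invertible.
\end{lemma}

\begin{proof}
To each formula $\Psi$ of size $k$ we attach a pencil $L_\Psi$ of size $k+1$, a
constant row $c_\Psi$ and a constant column $b_\Psi$. They will have the property
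that, wherever $\Psi$ is defined, $L_\Psi$ is invertible and
$\Psi=c_\Psi L_\Psi^{-1}b_\Psi$. Put
$\widehat L_\Psi=\left[\begin{smallmatrix}L_\Psi&b_\Psi\\c_\Psi&0\end{smallmatrix}\right]$.
For a leaf $\ell$, a sum $\Psi_1+\Psi_2$ and a product $\Psi_1\Psi_2$, take for
$L_\Psi$, respectively,
\[
\begin{bmatrix}1&-\ell\\0&1\end{bmatrix},\qquad
\begin{bmatrix}L_1&0\\0&L_2\end{bmatrix},\qquad
\begin{bmatrix}L_1&-b_1c_2\\0&L_2\end{bmatrix}.
\]
The corresponding rows are $(1,0)$, $(c_1,c_2)$, $(c_1,0)$, and the columns are
$\binom01$, $\binom{b_1}{b_2}$, $\binom{0}{b_2}$. For $\Psi_1^{-1}$ take the
pencil $\widehat L_{\Psi_1}$, whose inverse has last diagonal entry
$-\Psi_1^{-1}$, with the row $(0,\dots,0,-1)$ and the column
$(0,\dots,0,1)^{\mathsf T}$.

If $\Psi$ is defined at a tuple $X$ of dimension $N$, then taking a Schur
complement gives
\begin{equation}\label{eq:schur}
\rank\widehat L_\Psi(X)=(k+1)N+\rank\Psi(X).
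\end{equation}
Consider the pencils $\widehat L_\Psi$ where $\Psi$ is $\Phi$ or the input of an
inverse gate of $\Phi$. At a tuple where $\Phi$ is defined and nonzero, all these
$\Psi$ are defined and nonzero. So the pencils are full, by~\eqref{eq:schur}. Now
suppose that they are all invertible at $X$. Induction from the leaves,
using~\eqref{eq:schur}, shows that each such $\Psi$ is defined and invertible at
$X$.
\end{proof}

\subsection{Skew Laurent Series}\label{sec:skew}

Let $\sigma$ be an automorphism of a field $K$, with fixed field $K_0$.

\begin{fact}\label{fact:descent}
A subspace $W\subseteq K^N$ with $\sigma^{-1}(W)\subseteq W$ has a basis in
$K_0^N$.
\end{fact}

\begin{proof}
The two spaces have the same dimension, so they are equal. The reduced echelon
basis of $W$ is unique, and is therefore fixed by $\sigma$.
\end{proof}

Let $\cQ$ be the ring of formal series $\sum_{j\le j_0}c_j\xi^j$, with
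$j_0\in\Z$ and $c_j\in K$, multiplied by the rule $\xi c=\sigma(c)\xi$. It is a
skew field~\cite[\S1]{Lam01}. Applying $\sigma$ to the coefficients is an
automorphism of $\cQ$, namely conjugation by $\xi$. We regard the rows $\cQ^r$ as
a \emph{left} vector space over $\cQ$. For $a\ge0$ put
\[
\cP_a=\Bigl\{\,u=\sum_{j=0}^{a-1}u_j\xi^j\ :\ u_j\in K^{1\times r}\Bigr\}
\subseteq\cQ^r .
\]
We identify $u\in\cP_a$ with the row $(u_0,\dots,u_{a-1})\in K^{1\times ar}$.
Note that $\xi u=\sum_j\sigma(u_j)\xi^{j+1}$.

\begin{lemma}\label{lem:leading}
Let $a\geq1$.
\begin{enumerate}
\item If $\cS\subseteq\cQ^r$ is a $\cQ$-subspace of dimension $e$, then
$\dim_K(\cS\cap\cP_a)/(\cS\cap\cP_{a-1})\le e$. Consequently
$\dim_K(\cS\cap\cP_a)\le ea$.
\item If $C\subseteq\cP_a$ is a $K$-subspace with
$\xi(C\cap\cP_{a-1})\subseteq C$, then the $\cQ$-span of $C$ has dimension
$\dim_K C/(C\cap\cP_{a-1})$.
\end{enumerate}
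\end{lemma}

\begin{proof}
Suppose that $u^{(1)},\dots,u^{(k)}\in\cP_a$ are $K$-independent modulo
$\cP_{a-1}$, that is, their top coefficients $u^{(c)}_{a-1}$ are independent.
Take $q_1,\dots,q_k\in\cQ$, not all zero. Let $\delta$ be their largest degree,
and let $\gamma_c$ be the coefficient of $\xi^\delta$ in $q_c$. The coefficient
of $\xi^{\delta+a-1}$ in $\sum_cq_cu^{(c)}$ is
$\sum_c\gamma_c\,\sigma^\delta(u^{(c)}_{a-1})$, which is nonzero. So the
$u^{(c)}$ are $\cQ$-independent. This proves the first part.

For the second part, let $u^{(1)},\dots,u^{(k)}\in C$ be a basis of $C$ modulo
$C\cap\cP_{a-1}$. They are $\cQ$-independent, and we show that their span
contains every $v\in C$. Put $v^{(0)}=v$. Given $v^{(h)}\in C$, choose
$\gamma_{h,c}\in K$ with $v^{(h)}-\sum_c\gamma_{h,c}u^{(c)}\in\cP_{a-1}$, and put
\[
v^{(h+1)}=\xi\Bigl(v^{(h)}-\sum_c\gamma_{h,c}u^{(c)}\Bigr)\in C .
\]
For every $g\geq 0$ we then have
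$v=\sum_c\bigl(\sum_{h<g}\xi^{-h}\gamma_{h,c}\bigr)u^{(c)}+\xi^{-g}v^{(g)}$, and
the last term has degree less than $a-g$. Hence
$v=\sum_c\bigl(\sum_{h\ge0}\xi^{-h}\gamma_{h,c}\bigr)u^{(c)}$.
\end{proof}

\subsection{Cyclic Division Algebra}\label{sec:cyclic}

Let $K$ be a field containing a primitive $d$-th root of unity $\omega$, and let
$y,z$ be indeterminates. Let $\tau$ be the automorphism of $K(y,z)$ that fixes
$K(z)$ and sends $y$ to $\omega y$. For $g\in K(y,z)$ define the $d\times d$
matrices
\[
\dg(g)=\diag\bigl(g,\tau(g),\dots,\tau^{d-1}(g)\bigr),\qquad
\Pi=\begin{bmatrix}0&I_{d-1}\\z&0\end{bmatrix}.
\]
They satisfy $\Pi\dg(g)=\dg(\tau(g))\Pi$ and $\Pi^d=zI_d$. Hence the matrices
$\sum_{c=0}^{d-1}\dg(g_c)\Pi^c$ form a ring $D$. The $(j,k)$ entry of such a
matrix is
\begin{equation}\label{eq:entry}
z^{[k<j]}\,\tau^j\bigl(g_{(k-j)\bmod d}\bigr).
\end{equation}
The following lemma is standard; see \cite[\S14]{Lam01} and \cite{IQS17}.

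\begin{lemma}\label{lem:division}
The ring $D$ is a division algebra over $K(y^d,z)$. The rank over $K(y,z)$ of any
block matrix with blocks in $D$ is a multiple of $d$.
\end{lemma}

\begin{proof}
The algebra $D$ has dimension $d^2$ over $K(y^d,z)$, so it suffices to exclude
zero divisors. After multiplication by a nonzero element of this field, any
element of $D$ has all its $g_c$ in $K(y)[z]$. It is then, in a unique way, a
finite sum $\sum_{c\ge0}\dg(h_c)\Pi^c$ with $h_c\in K(y)$. The product of two
nonzero sums of this form has a nonzero top term. So $D$ is a division algebra.
Gaussian elimination over $D$ brings any block matrix to a diagonal form with
blocks $I_d$ and $0$, and preserves its rank over $K(y,z)$.
\end{proof}

\section{Rank of a Full Pencil on Hankel Matrices}\label{sec:hankel}

In this section we show that a full pencil has small corank on the Hankel
matrices of the introduction. Fix $K,\sigma,K_0$ as in Section~\ref{sec:skew} and
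an integer $d\ge1$. Fix a full $r\times r$ pencil $L=A_0+\sum_iA_ix_i$ over a
subfield of $K_0$. Finally, fix $f_0,\dots,f_n\in K$ such that
\begin{equation}\label{eq:indep}
\text{the elements }\sigma^l(f_i),\quad 0\le i\le n,\ \ 0\le l\le 2d-2,\quad
\text{are linearly independent over }K_0 .
\end{equation}
Put $M=\sum_{i=0}^nf_iA_i$, and consider the $ar\times br$ block matrices
\[
H_{a,b}=\bigl(\sigma^{j+k}(M)\bigr)_{0\le j<a,\ 0\le k<b}.
\]
Let $C(a,b)\subseteq\cP_a$ be the left kernel of $H_{a,b}$. That is,
$u\in C(a,b)$ if and only if
\begin{equation}\label{eq:kernel}
\sum_{j=0}^{a-1}u_j\,\sigma^{j+k}(M)=0\qquad\text{for }0\le k<b .
\end{equation}
In particular $C(a,0)=\cP_a$, $C(0,b)=0$ and $C(a,b)\cap\cP_{a-1}=C(a-1,b)$.

The Hankel structure gives two relations. The first shifts the rows: for
$u\in\cP_{a-1}\subseteq\cP_a$ and $v\in K^{br}$,
\begin{equation}\label{eq:rowshift}
\sigma\bigl(u\,H_{a,b}\,v\bigr)=(\xi u)\,H_{a,b}\,\sigma(v).
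\end{equation}
Indeed, both sides equal $\sum_{j,k}\sigma(u_j)\sigma^{j+k+1}(M)\sigma(v_k)$,
where $v_k\in K^r$ are the blocks of $v$. The second shifts the columns: for
$b\ge1$,
\begin{equation}\label{eq:colshift}
C(a,b)\subseteq C(a,b-1)\qquad\text{and}\qquad
\sigma^{-1}\bigl(C(a,b)\bigr)\subseteq C(a,b-1).
\end{equation}
The first inclusion drops the equation $k=b-1$ from~\eqref{eq:kernel}. The second
drops the equation $k=0$ and applies $\sigma^{-1}$ to the others.

Let $\cS(a,b)$ be the $\cQ$-span of $C(a,b)$, and put
$\alpha(a,b)=\dim_\cQ\cS(a,b)\le r$. By~\eqref{eq:rowshift} we have
$\xi\,C(a-1,b)\subseteq C(a,b)$. So Lemma~\ref{lem:leading}(2) gives
\begin{equation}\label{eq:alpha}
\alpha(a,b)=\dim_KC(a,b)-\dim_KC(a-1,b)\qquad(a\geq 1).
\end{equation}
The key lemma says that, once $b\geq a$, each new block column lowers $\alpha$.

\begin{lemma}\label{lem:drop}
If $1\le a\le b\le d$ and $\alpha(a,b)>0$, then $\alpha(a,b)<\alpha(a,b-1)$.
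\end{lemma}

\begin{proof}
By~\eqref{eq:colshift} we have $\cS(a,b)\subseteq\cS(a,b-1)$. Suppose, for a
contradiction, that these are the same space $\cS$, of dimension $e>0$. Since
$\cS$ is spanned by $C(a,b)$, the second inclusion in~\eqref{eq:colshift} gives
$\sigma^{-1}(\cS)\subseteq\cS$. Write $H=H_{a,b}$, and define
\[
W=\cS\cap\cP_a,\qquad W'=\cS\cap\cP_{a-1},\qquad
Z=\{v\in K^{br}: uHv=0\text{ for all }u\in W\}.
\]
We bound the codimension of $Z$ from above and from below.

\begin{claim}\label{claim:upper}
We have $\codim Z\le e(a-1)$, and $Z$ has a basis in $K_0^{br}$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:leading}(1), $\dim W/W'\le e$ and $\dim W'\le e(a-1)$. The
space $C(a,b)$ lies in $W$, and by~\eqref{eq:alpha} its image in $W/W'$ has
dimension $e$. Therefore
\begin{equation}\label{eq:W}
\dim W/W'=e\qquad\text{and}\qquad W=W'+C(a,b).
\end{equation}
Every $u\in C(a,b)$ satisfies $uH=0$. So $Z$ is already cut out by the equations
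$uHv=0$ with $u\in W'$, and $\codim Z\le\dim W'\le e(a-1)$.

Now let $v\in Z$ and $u\in W'$. Then $\xi u\in W$, and~\eqref{eq:rowshift} gives
\[
\sigma\bigl(uH\sigma^{-1}(v)\bigr)=(\xi u)Hv=0 .
\]
Thus $\sigma^{-1}(v)$ satisfies all the equations coming from $W'$, and so lies
in $Z$. Fact~\ref{fact:descent} provides the basis.
\end{proof}

\begin{claim}\label{claim:lower}
We have $\codim Z\ge eb$.
\end{claim}

\begin{proof}
Both $\cS$ and $\cP_a$ are stable under $\sigma^{-1}$, and hence so is $W$. By
Fact~\ref{fact:descent}, $W$ has a basis with entries in $K_0$.
By~\eqref{eq:W}, this basis contains $e$ rows $u^{(1)},\dots,u^{(e)}$ whose top
coefficients $u^{(c)}_{a-1}$ are independent. Let $\lambda$ be a commuting
indeterminate, and let $P(\lambda)$ be the $e\times r$ matrix with rows
$\sum_ju^{(c)}_j\lambda^j$. Its coefficient of $\lambda^{a-1}$ has rank $e$, so
$P(\lambda)$ has rank $e$ over $K_0(\lambda)$.

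Take $v\in Z\cap K_0^{br}$ and put $v(\lambda)=\sum_{k<b}v_k\lambda^k$. For each
$c$,
\[
0=u^{(c)}Hv=\sum_{i=0}^n\ \sum_{l=0}^{a+b-2}\sigma^l(f_i)
\Bigl(\sum_{j+k=l}u^{(c)}_jA_iv_k\Bigr).
\]
The inner sums lie in $K_0$ and $a+b-2\le 2d-2$, so they all vanish
by~\eqref{eq:indep}. In other words, $P(\lambda)A_iv(\lambda)=0$ for every $i$.

By Lemma~\ref{lem:shrunk}, all these vectors $v(\lambda)$ lie in one subspace
$U\subseteq K_0(\lambda)^r$ of dimension at most $r-e$. The projection onto some
$\dim U$ coordinates is injective on $U$, and each coordinate of $v(\lambda)$ is
a polynomial of degree less than $b$. Hence
$\dim_{K_0}(Z\cap K_0^{br})\le(r-e)b$. Since $Z$ has a basis in $K_0^{br}$, we
conclude that $\dim_KZ\le(r-e)b$.
\end{proof}

The two claims give $eb\le e(a-1)$. This is impossible, because $e>0$ and
$b\ge a$.
\end{proof}

Summing these drops gives the main result of the section.

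\begin{theorem}\label{thm:hankel}
Let $f_0,\dots,f_n$ satisfy~\eqref{eq:indep}, and let
$R_i=\bigl(\sigma^{j+k}(f_i)\bigr)_{0\le j,k<d}$. Then every full $r\times r$
pencil $A_0+\sum_iA_ix_i$ over a subfield of $K_0$ satisfies
\[
\rank\Bigl(\sum_{i=0}^nA_i\otimes R_i\Bigr)\ \ge\ rd-\binom r2 .
\]
\end{theorem}

\begin{proof}
Up to permutations of rows and columns, the matrix is $H_{d,d}$. Fix
$1\le a\le d$. Start from $\alpha(a,a-1)\le r$ and apply Lemma~\ref{lem:drop} for
$b=a,\dots,d$. This gives $\alpha(a,d)\le\max\{0,\,r-(d-a+1)\}$.
By~\eqref{eq:alpha}, the left kernel of $H_{d,d}$ has dimension
\[
\sum_{a=1}^d\alpha(a,d)\ \le\ \sum_{j=1}^{r}(r-j)\ =\ \binom r2 .\qedhere
\]
\end{proof}

\section{Embedding the Hankel Matrices inside a Division Algebra}
\label{sec:embed}

We now make the matrices $R_i$ explicit and remove the remaining corank. Given
$n$, $r$ and $p$, choose
\begin{itemize}
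\item $d$, the least integer greater than $\binom r2$ that is nonzero in $\PP$;
\item $m=dm'$, where $m'$ is the least integer with $m'\ge2n+2$ that is nonzero
in $\PP$.
\end{itemize}
Then $d\le\binom r2+2$ and $m\le(2n+3)d$. If $p=0$, then $d=\binom r2+1$.

Let $\F$ be any field of characteristic $p$. Since $m\ne0$ in $\F$, its algebraic
closure contains a primitive $m$-th root of unity $\zeta$. Put $K=\F(\zeta)(t)$,
and let $\sigma$ fix $\F(\zeta)$ and send $t$ to $\zeta t$. The fixed field is
$K_0=\F(\zeta)(t^m)$, and $1,t,\dots,t^{m-1}$ is a basis of $K$ over $K_0$. Let
\[
f=1+t+\dots+t^{m-1},\qquad f_i=\sigma^{2di}(f)\quad(0\le i\le n).
\]
In this basis, the coordinates of $f,\sigma(f),\dots,\sigma^{m-1}(f)$ form the
invertible Vandermonde matrix $(\zeta^{c\mu})_{0\le c,\mu<m}$. The integers
$2di+l$, with $0\le i\le n$ and $0\le l\le2d-2$, are distinct and less than $m$.
Hence~\eqref{eq:indep} holds, and Theorem~\ref{thm:hankel} applies to the
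matrices
\[
R_i[j,k]=\sum_{\mu=0}^{m-1}\zeta^{\mu(2di+j+k)}\,t^\mu .
\]

Let $D$ be the division algebra of Section~\ref{sec:cyclic} for this field $K$
and $\omega=\zeta^{m'}$. We lift $R_i$ to $D$ by interpolating each cyclic
diagonal, in the manner of~\cite{IQS17,OAI26c}. Put
\[
g_{i,c}=\sum_{l=0}^{d-1}\sum_{\nu=0}^{d-1}
R_i\bigl[l,(l+c)\bmod d\bigr]\,\omega^{-\nu l}y^\nu,
\qquad
\widetilde R_i=\sum_{c=0}^{d-1}\dg(g_{i,c})\Pi^c\ \in D .
\]
By~\eqref{eq:entry}, and with the abbreviation $l'=(l+k-j)\bmod d$,
\begin{equation}\label{eq:explicit}
\widetilde R_i[j,k]=z^{[k<j]}\sum_{l=0}^{d-1}\sum_{\nu=0}^{d-1}\sum_{\mu=0}^{m-1}
\zeta^{\,\mu(2di+l+l')+m'\nu(j-l)}\;t^\mu y^\nu .
\end{equation}

\begin{theorem}\label{thm:division}
For every full pencil $A_0+\sum_iA_ix_i$ over $\F$ of size at most $r$, the
matrix $\sum_{i=0}^nA_i\otimes\widetilde R_i$ is invertible.
\end{theorem}

\begin{proof}
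Let $\rho\le r$ be the size of the pencil. The sum
$\sum_{\nu<d}\omega^{\nu(j-l)}$ equals $d$ if $l=j$, and is $0$ for the other
$l<d$. So setting $y=z=1$ turns $\widetilde R_i$ into $dR_i$, and $d\neq0$ in
$\F$. Specialization cannot increase the rank. Theorem~\ref{thm:hankel} therefore
gives
\[
\rank\Bigl(\sum_iA_i\otimes\widetilde R_i\Bigr)\ \ge\ \rho d-\binom\rho2\ >\
(\rho-1)d .
\]
The $d\times d$ blocks of this matrix are $\F$-linear combinations of the
$\widetilde R_i$, so they lie in $D$. By Lemma~\ref{lem:division} the rank is a
multiple of $d$, and hence it equals $\rho d$.
\end{proof}

\begin{remark}
The constant pencil $1$ is full, so $\widetilde R_0$ is invertible. Take $r=s+2$.
By Lemma~\ref{lem:linearize}, the single tuple
$(\widetilde R_0^{-1}\widetilde R_i)_{1\le i\le n}\in D^n$ then hits all rational
formulas of size at most $s$. Hitting sets inside a division algebra of small
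index were asked for in~\cite{ACM22}. Here the index is at most
$\binom{s+2}2+2$, for every inversion height and every field.
\end{remark}

\section{Putting the Pieces Together}\label{sec:together}

It remains to eliminate $\zeta$ and the indeterminates $t,y,z$. We keep the
parameters $d$ and $m$ of Section~\ref{sec:embed}, and put
\[
\Delta=(rd+1)(rd^2)(rdm)^2=O(n^2r^{18}).
\]

\begin{proposition}\label{prop:generator}
Given $n,r,p$, one can construct in deterministic polynomial time matrices
$G_0,\dots,G_n\in\M_d(\Z[T])$ with the following property. For every field $\F$
of characteristic $p$ and every full pencil $L=A_0+\sum_iA_ix_i$ over $\F$ of
size at most $r$, the polynomial
\[
\delta_L=\det\Bigl(\sum_{i=0}^nA_i\otimes G_i\Bigr)\in\F[T]
\]
is nonzero and has degree less than $\Delta$. In particular, this holds for
$\delta_1=\det G_0$.
\end{proposition}

\begin{proof}
As in~\cite{ACM22}, we replace the root of unity by an indeterminate.
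In~\eqref{eq:explicit}, reduce each exponent of $\zeta$ to the range
$\{0,\dots,m-1\}$ and write $w$ in place of $\zeta$. This gives matrices $G_i'$
over $\Z[w,t,y,z]$ that depend only on $n,r,p$.

The polynomial $\det\bigl(\sum_iA_i\otimes G_i'\bigr)$ is nonzero, because it is
nonzero at $w=\zeta$ by Theorem~\ref{thm:division}. The entries of $G_i'$ have
degrees at most $1$, $d-1$, $m-1$, $m-1$ in $z,y,t,w$, respectively. So the
corresponding degrees of the determinant are less than
\[
B_1=rd+1,\qquad B_2=rd^2,\qquad B_3=rdm,\qquad B_4=rdm .
\]
Obtain $G_i$ from $G_i'$ by the Kronecker substitution $z=T$, $y=T^{B_1}$,
$t=T^{B_1B_2}$, $w=T^{B_1B_2B_3}$. It sends distinct monomials of the determinant
to distinct powers of $T$, with exponents less than $B_1B_2B_3B_4=\Delta$. Each
entry of $G_i$ is a sum of $d^2m$ explicit powers of $T$ with exponents less than
$\Delta$, so the construction takes polynomial time.
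\end{proof}

Let $h\in\F[T]$ be monic and nonconstant, with companion matrix $C_h$.
Substituting $C_h$ for $T$ in each entry of $G_i$ gives a matrix $G_i(C_h)$ of
dimension $d\deg h$. When $G_0(C_h)$ is invertible, define
\[
X^h=\bigl(G_0(C_h)^{-1}G_1(C_h),\ \dots,\ G_0(C_h)^{-1}G_n(C_h)\bigr).
\]

\begin{lemma}\label{lem:specialize}
Let $L_1,\dots,L_k$ be full pencils over $\F$ of size at most $r$.
\begin{enumerate}
\item If $h$ is coprime to $\delta_1,\delta_{L_1},\dots,\delta_{L_k}$, then $X^h$
is defined and every $L_j(X^h)$ is invertible.
\item Every family of $(k+1)\Delta$ pairwise coprime, monic, nonconstant
polynomials contains such an $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix over the commutative ring $\F[C_h]\cong\F[T]/(h)$ is invertible when its
determinant is a unit. So $G_0(C_h)$ is invertible, and so is
$\sum_iA_i\otimes G_i(C_h)$ for each of the given pencils. The latter matrix
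equals $(I\otimes G_0(C_h))\,L_j(X^h)$, which proves the first part.

The product $\delta_1\delta_{L_1}\cdots\delta_{L_k}$ is nonzero and has degree
less than $(k+1)\Delta$. So it shares a factor with fewer than $(k+1)\Delta$
members of a pairwise coprime family.
\end{proof}

\subsection*{Hitting sets for formulas and pencils}

For a given $J$ we need $J$ pairwise coprime polynomials of one small degree.
There are two cases.
\begin{itemize}
\item If $J$ distinct field elements $\theta$ are available, take the polynomials
$T-\theta$. When $p=0$ or $p\ge J$, we use $\theta=0,1,\dots,J-1$.
\item If $0<p<J$ and we want entries in $\PP$, let $e$ be the least positive
integer with $p^e\ge2eJ$. Then $e=O(\log J)$ and $p^e\le2eJ^2$. There are at
least $p^e/(2e)\ge J$ monic irreducible polynomials of degree $e$ over
$\PP$~\cite[Chapter~19]{Sho09}, and exhaustive search finds $J$ of them in time
$\poly(J)$. They remain pairwise coprime over every extension of $\PP$.
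\end{itemize}
Let $\cH(r,J)$ consist of the tuples $X^h$, where $h$ runs over the members of
the family for which $G_0(C_h)$ is invertible. Their dimension is $d$ in the
first case and $O(d\log J)$ in the second.

The set takes $\poly(n,r,J)$ field operations to compute. In characteristic zero,
with the above choice of $\theta$, the entries of $G_i(\theta)$ are integers of
$O(\Delta\log (2J))$ bits. Exact Gaussian elimination then gives $X^h$ in
polynomially many bit operations.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=s+2$, $J=(s+1)\Delta=O(n^2s^{19})$ and $\cH=\cH(r,J)$. Let $\Phi$ be a
nonzero formula of size at most $s$. Lemma~\ref{lem:linearize} provides at most
$s$ full pencils of size at most $r$. By Lemma~\ref{lem:specialize}, they are all
invertible at one tuple of $\cH$. At that tuple $\Phi$ is defined and invertible.
The stated dimensions follow from the choice of $d$.
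\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pencil}]
Take $J=2\Delta$ and $\cH=\cH(r,J)$. This set is nonempty by
Lemma~\ref{lem:specialize}. Let $\rho=\ncrank L\le r$. By
Fact~\ref{fact:ncrank}, no tuple gives rank more than $\rho N$, which settles the
case $\rho=0$. Otherwise $L$ has a full $\rho\times\rho$ submatrix. By
Lemma~\ref{lem:specialize}, this submatrix is invertible at some $X\in\cH$, and
then $\rank L(X)=\rho N$.
\end{proof}

\subsection*{A single hitting point}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Take $r=s+2$, and let $h$ be a monic irreducible polynomial of degree $\Delta$
over $\F$. For $\F=\Q$ use $h=T^\Delta-2$. For a fixed finite field, Shoup's
deterministic algorithm~\cite{Sho90} finds an irreducible polynomial of any
prescribed degree in time polynomial in that degree.

For every full pencil $L$ over $\F$ of size at most $r$, the polynomial
$\delta_L$ is a nonzero element of $\F[T]$ of degree less than $\Delta$. So $h$
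is coprime to all of these polynomials. By Lemma~\ref{lem:specialize}(1), the
tuple $X=X^h$ is defined, and every such pencil is invertible at $X$. The two
assertions now follow from Lemma~\ref{lem:linearize} and
Fact~\ref{fact:ncrank}. The dimension is $d\Delta=O(n^2s^{20})$, and $X$ is
computed in polynomial time by exact linear algebra.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that RIT and noncommutative rank admit polynomial-size hitting sets
over every field, with matrices of quadratic dimension when the field is large
enough. A gap remains: random matrices of dimension $r-1$ already suffice for a
full pencil of size $r\geq2$~\cite{DM17}. We do not know whether linear dimension
can be achieved by an explicit set of polynomial size.

Under hypothesis~\eqref{eq:indep} alone, the error term in
Theorem~\ref{thm:hankel} cannot be improved by more than a constant factor. Take
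the $r\times r$ pencil with $r^2$ distinct variables, and give its
$(\mu,\nu)$ variable the element $g_\mu h_\nu$. Here the $\sigma^l(g_\mu)$ and
$\sigma^l(h_\nu)$, for $l\in\Z$, are independent indeterminates. Every block of
$H_{d,d}$ then has rank one, so the corank is at least $d(r-d)$. For
$d=\lfloor r/2\rfloor$ this is $\lfloor r^2/4\rfloor$.

It would also be interesting to bring the dimension of the single point in
Theorem~\ref{thm:point} closer to that of the hitting set.

\end{document}
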